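\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\DT}{\overline{\mathrm{DT}}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\oM}{\overline{M}}

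\title{Entropy Bounds for Curve and Surface Counts on Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the five-dimensional BPS indices of any projective Calabi-Yau threefold are at most $\exp(Cd^{3/2}\log 2d)$ in degree $d$, and we give a corresponding bound for stable pair invariants. Up to the logarithm, this is the growth predicted by black hole entropy. We also show that Donaldson-Thomas invariants of two-dimensional sheaves grow subexponentially. Hence their generating series are holomorphic on the upper half plane for every divisor class.

The proof begins with a factorial bound for Gromov-Witten invariants of every genus. A wall-crossing argument and a Birkhoff factorization then show that the invariants of genus $O(d^{3/2})$ control all the others.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

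We bound the curve counts of a compact Calabi-Yau threefold in all genera at once. Here a \emph{Calabi-Yau threefold} is a smooth complex projective threefold $X$ with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$. Let $n_{g,\beta}$ be its Gopakumar-Vafa invariants and $P_{n,\beta}$ its stable pair invariants. Its \emph{five-dimensional BPS indices} \cite{KKV,HKMT} are
\[
\Omega(\beta,m):=\sum_{g\ge0}\binom{2g+2}{g+1+m}\,n_{g,\beta},\qquad m\in\bZ .
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau threefold with an ample class $H$. There is a constant $C$ so that for each curve class $\beta$ of degree $d=H\cdot\beta>0$ and each $n\in\bZ$,
\[
\sum_{m\in\bZ}|\Omega(\beta,m)|\le \exp\big(Cd^{3/2}\log 2d\big),\qquad
|P_{n,\beta}|\le \exp\big(Cd^{3/2}\log 2d\big)\,(1+|n|)^{2d}.
\]
\end{theorem}

The indices $\Omega(\beta,m)$ are expected to count the states of the black holes of \cite{BMPV}, whose entropy is of order $d^{3/2}$. This prediction was made in \cite{KKV} and tested numerically in \cite{HKMT,AKP}. Theorem \ref{main} proves the upper bound on every Calabi-Yau threefold, up to a logarithm. We do not remove the logarithm, and we prove no lower bound.

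Our starting point is McLean's factorial bound for genus zero Gromov-Witten invariants of arbitrary projective varieties \cite{McLean}. (For targets with torus actions see also \cite{Iritani,Milanov}.) Estimates of that kind do not suffice here. The genus of a curve of degree $d$ can be of order $d^2$ \cite{Liu}, so even a bound $(2g)!\,C^{g+d}$ in every genus gives only $\exp(Cd^2\log 2d)$ when applied term by term. Theorem \ref{main} reflects a cancellation between different genera.

The same mechanism bounds the Joyce-Song invariants $\DT(\gamma)$ of $H$-Gieseker semistable two-dimensional sheaves \cite{JS}.

\begin{theorem}\label{surfaces}
Let $\gamma$ be the numerical class of a two-dimensional sheaf on a Calabi-Yau threefold. There is a constant $C_\gamma$ so that
\[
\big|\DT(\gamma-n\pt)\big|\le\exp\big(C_\gamma\, n^{3/4}\log n\big)\quad\text{for all } n\ge2 .
\]
\end{theorem}

\begin{corollary}
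The series $\sum_{n\in\bZ}\DT(\gamma-n\pt)\,e^{2\pi i n\tau}$ converges absolutely and is holomorphic for $\operatorname{Im}\tau>0$.
\end{corollary}
\begin{proof}
The coefficients vanish for $n\ll0$ by boundedness (Section \ref{notation}), and they grow subexponentially by Theorem \ref{surfaces}.
\end{proof}

The S-duality conjecture predicts that these series are modular or mock modular forms \cite{MSW,DM,AP,Sheshmani}. The corollary establishes the holomorphy part of this prediction, with no restriction on the divisor class, the Picard rank or the supports of the sheaves. Modularity would replace $n^{3/4}\log n$ by $n^{1/2}$, which we do not prove.

Let us outline the argument. The positive genus Gopakumar-Vafa contributions in class $\beta$ form a Laurent polynomial $F_\beta(y)$ with $F_\beta(y)=F_\beta(y^{-1})$ and exponents of size $O(d^2)$. Its Taylor coefficients at $y=1$ are expressed through Gromov-Witten invariants. In Section \ref{gw} we bound these by adapting McLean's method of marking hyperplane sections and degenerating to a normal cone. If the exponents of $F_\beta$ were $O(d^{3/2})$, interpolation would finish the proof.

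The larger exponents come from curves lying on surfaces of low degree. Section \ref{wall} expresses them through invariants of two-dimensional sheaves. Wall-crossing of this type is due to Denef-Moore \cite{DM}, Toda \cite{Toda} and Feyzbakhsh-Thomas \cite{FT}; see also \cite{AFKPS}. Our version takes place among coherent sheaves and needs only the classical Bogomolov inequality, not its refinements \cite{LLPZ}. We have no suitable bound for the surface invariants at this stage, so in Section \ref{elim} we eliminate them. This is possible because the counts of rank one sheaves are unchanged by tensoring with a line bundle.

Here is a model for the last two steps. Suppose that below $y^{-L}$ each $F_d$ agrees with $y^{-d^2}\vartheta(y)$, where $\vartheta$ is an unknown power series independent of $d$. Then $F_d-y^{1-2d}F_{d-1}$ has no very negative exponents. By symmetry, $F_d-y^{2d-1}F_{d-1}$ has no very positive ones. A Birkhoff factorization merges the two relations into a single recursion
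\[
F_d-(y^{2d-1}+y^{1-2d})F_{d-1}+\cdots=R_d ,
\]
where $R_d$ has exponents $O(L+d)$. Now $R_d$ is bounded in terms of its first $O(L+d)$ Taylor coefficients, and solving the recursion bounds $F_d$, and hence $\vartheta$. Section \ref{argument} carries this out for the actual, nonlinear, relations.

\section{Notation and Conventions}\label{notation}

We fix $X$ and $H$. Divisor and curve classes are taken up to numerical equivalence, and $|\cdot|$ is a fixed norm on such classes. We may assume that $H$ is primitive, and we put $h:=H^3$. An effective divisor or curve class has norm bounded by a multiple of its degree. The letter $C$ denotes a constant which depends only on $(X,H)$ and may change from line to line.

For a Laurent series $a(y)$, we let $\ord a$ be its lowest exponent. For a Laurent polynomial, $\|a\|$ is the sum of the absolute values of its coefficients, and its \emph{width} is the largest absolute value of an exponent.

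Let $N_{g,\beta}$ be the Gromov-Witten invariants. With $y=e^{iu}$, the $n_{g,\beta}$ are defined by
\begin{equation}\label{GV}
\sum_{g,\ \beta\ne0}N_{g,\beta}u^{2g-2}Q^\beta=\sum_{g,\ \beta\neq0}\ \sum_{k\ge1}\frac{n_{g,\beta}}{k}\,(2-y^k-y^{-k})^{g-1}Q^{k\beta}.
\end{equation}
We write the right-hand side as $\sum_\beta(F^0_\beta+F_\beta)Q^\beta$, where $F^0_\beta$ collects the terms with $g=0$ and is expanded at $y=0$. Let $\PT_\beta:=\sum_nP_{n,\beta}(-y)^n$, with $\PT_0=1$. We use the following known results.

\begin{enumerate}
\item For each $\beta$, only finitely many $n_{g,\beta}$ are nonzero \cite{IP,DIW}. So $F_\beta$ is a Laurent polynomial, invariant under $y\mapsto y^{-1}$.
\item The MNOP correspondence \cite{Pardon}: $\sum_\beta\PT_\beta Q^\beta=\exp\sum_\beta(F^0_\beta+F_\beta)Q^\beta$.
\item The DT/PT correspondence \cite{Bridgeland}: the series counting ideal sheaves in class $\beta$ is $\PT_\beta$ times a unit of $\bQ[[y]]$ which is independent of $\beta$.
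\item Boundedness \cite[Theorem 4.4]{Langer}: semistable two-dimensional sheaves with given $H^2\ch_1$ and $H\ch_2$, and with Euler characteristic bounded below, form a bounded family.
\end{enumerate}
A one-dimensional subscheme $Z$ of degree $d$ satisfies Castelnuovo's inequality $\chi(\cO_Z)\ge-Cd^2$. By (2) and (3),
\begin{equation}\label{castelnuovo}
\ord\PT_\beta\ge-Cd^2,\qquad \text{and $F_\beta$ has width at most $Cd^2$.}
\end{equation}

\section{A Factorial Bound in All Genera}\label{gw}

This section is devoted to the following estimate. Its notation is not used elsewhere.

\begin{prop}\label{factorial}
We have $|N_{g,\beta}|\le n^{Cn}$, where $n:=g+d+1$.
\end{prop}

\subsection{Inequalities for Nef Classes}

Let $Y$ be an integral Deligne-Mumford stack of dimension $m$ with projective coarse space. We write $B_1\le B_2$ if, on the normalization, $B_2-B_1$ is a sum of nef and effective classes. If both are nef, then replacing $B_1$ by $B_2$ does not decrease a top product of nef classes. For a vector bundle $G$, let $P_G$ be the bundle of lines in $G\oplus\cO$ and let $\zeta_G$ be its divisor at infinity. Against products of nef classes, the $i$th Chern and Segre classes of a nef bundle have degree between $0$ and that of $c_1^i$ \cite[Section 2]{DPS}.

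\begin{lemma}\label{bezout}
Let $B$ be nef and let $G$ be a bundle of rank $r$ with $G^\vee\otimes B$ nef. Let $Z$ be the zero scheme of a section $\sigma$ of $G$, and let $\sum m_\Gamma[\Gamma]$ be the cycle of its normal cone.
\begin{enumerate}
\item If $c_1(G^\vee)\le aB$ with $a\ge0$, then $\int_{P_G}(\zeta_G+2B)^{m+r}\le2^{m+r}(a+r+1)^m\int_YB^m$.
\item $\sum m_\Gamma\int_{\overline\Gamma}(\zeta_G+B)^m\le\int_YB^m$, where closures are taken in $P_G$.
\item Each irreducible component $Z'$ of $Z$ satisfies $\int_{Z'}B^{\dim Z'}\le2^m\int_YB^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $\zeta_G+B$ is nef, and its powers push forward to the Segre classes of the nef bundle $(G^\vee\oplus\cO)\otimes B$. Expanding $((\zeta_G+B)+B)^{m+r}$ gives (1).

As $t\to\infty$, the graph of $t\sigma$ specializes to $\sum m_\Gamma[\overline\Gamma]$ plus an effective cycle \cite[Remark 5.1.1]{Fulton}. Since $\zeta_G$ is trivial on the graph, this gives (2).

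For (3), choose $\Gamma$ dominating $Z'$. Then
\[
\int_{Z'}B^{\dim Z'}\le\int_{\overline\Gamma}B^{\dim Z'}(\zeta_G+B)^{m-\dim Z'}\le\int_{\overline\Gamma}(\zeta_G+2B)^m\le2^m\int_{\overline\Gamma}(\zeta_G+B)^m .\qedhere
\]
\end{proof}

\subsection{The Virtual Class}

Embed $X$ in $\bP^N$ by a multiple of $H$. In this section $d$ is the degree in $\bP^N$. Choose $\delta\ge2$ so that $X$ is cut out by forms of degree $\delta$. Choose $c\ge1$ so that $T_X(c)$ is generated by $b$ vector fields $\theta_1,\dots,\theta_b$ whose homogeneous coefficients are forms of degree $c+1$.

Let $M:=\oM_{g}(X,\beta)$, with universal curve $\pi$ and universal map $f$, and put $L:=f^*\cO(1)$. The sheaf $E:=R^1\pi_*(L^{-c})^{\oplus b}$ is a vector bundle of rank $r\le Cn$. The $\theta_a$ give a smooth surjection from $E$ to $h^1/h^0(R\pi_*f^*T_X)$. The latter contains the intrinsic normal cone $\mathfrak C$ of $M$ relative to the stack $\mathfrak M_g$ of prestable curves \cite{BF}. The preimage of $\mathfrak C$ in $E$ has pure dimension $r$. Writing its cycle as $\sum m_\alpha[C_\alpha]$, we have
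\[
N_{g,\beta}=\sum m_\alpha\int_{\overline{C_\alpha}}c_r\big(E(\zeta_E)\big).
\]

The bundle $E^\vee=\pi_*(\omega\otimes L^c)^{\oplus b}$ is nef. Indeed, given a curve in $M$, choose a hypersurface of degree $c$ transverse to its generic stable map. After a finite base change, mark the intersection points $\sigma_i$ and take the stable model, which does not change $E$. Then $\pi_*\omega(\sum\sigma_i)\to\pi_*(\omega\otimes L^c)$ is generically an isomorphism. Its source is an extension of a trivial bundle by the Hodge bundle, so it is nef. It follows that $\eta:=\zeta_E+c_1(E^\vee)$ is nef and
\begin{equation}\label{Nbound}
|N_{g,\beta}|\le\sum m_\alpha\int_{\overline{C_\alpha}}\eta^r .
\end{equation}

\subsection{A Chart}

Choose a hyperplane $H_0=\{x_0=0\}$ transverse to $X$ and to one stable map in the support of each $C_\alpha$. Put $z_j:=x_j/x_0$ and $s:=(\delta+1)d$. Let $\oM:=\oM_{g,d+s}$. Let $\bp$ be the sum of the first $d$ marked points $p_i$, and let $\bq$ be the sum of the others. On $\oM$ define the vector bundles
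\[
T:=\pi_*(\cO(\bp)|_\bp)^{\oplus N},\qquad V:=R^1\pi_*\cO(-\bq)^{\oplus N},\qquad
\widetilde E:=R^1\pi_*\cO(-(c+2)\bp-\bq)^{\oplus b}\oplus T .
\]
Let $Y:=P_T\times X^s$. Let $\xi$ be the sum of $\zeta_T$ and the $s$ pullbacks of $H_0$.

A point of $Y-\xi$ prescribes polar parts at $\bp$ and values at $\bq$ for $N$ functions $z_1,\dots,z_N$. The connecting map of
\[
0\to\cO(-\bq)\to\cO(\bp)\to\cO(\bp)|_\bp\oplus\cO_\bq\to0
\]
therefore gives a section $\sigma$ of $G:=V(\xi)$ over $Y$. Over its zero scheme $Z$ these data come from unique sections $z_j$ of $\cO(\bp)\otimes\pi^*\cO(\xi)$.

Let $U\subset Z-\xi$ be the open substack where $z$ has a pole at each $p_i$ and each component of the curve carries exactly $\delta+1$ points of $\bq$ for each point of $\bp$. There $H^0(\cO(\delta\bp-\bq))=0$, so $(1:z)$ is a stable map to $X$. We keep the part of $U$ where it has class $\beta$. Thus $U$ parameterizes stable maps transverse to $H_0$, together with an ordering of $f^{-1}(H_0)$ and $s$ further points. In particular $U\to M$ is smooth of relative dimension $s$.

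In the coordinates $z$, the coefficients of the $\theta_a$ are polynomials of degree at most $c+2$. Multiplication by them, together with the connecting map $T\to V$, defines
\[
\phi:\widetilde E\to V((c+2)\xi)\quad\text{over } Z.
\]
Over $U$ we have $L=\cO(\bp)$, so there is also a natural surjection $\widetilde E\to E$, which is zero on $T$.

\begin{lemma}\label{chart}
There are distinct components $\Gamma_\alpha$ of the normal cone of $U$ in $Y$, with multiplicities $m_\alpha$, such that $\phi^{-1}(\Gamma_\alpha)$ is an affine bundle over $\Gamma_\alpha$ and dominates $C_\alpha$.
\end{lemma}
\begin{proof}
The normal cone maps smoothly to $\mathfrak C$, and its image meets every component. Choose $\Gamma_\alpha$ dominating the component which corresponds to $C_\alpha$. It has multiplicity $m_\alpha$.

Fix a point of $U$ and let $\mathcal T:=f^*T_X(-\log H_0)$. This is a subbundle of $f^*T_{\bP^N}(-\log H_0)=\cO(\bp)^{\oplus N}$, and the quotient embeds in a sum of copies of $\cO(\delta\bp)$. Hence $H^1(\mathcal T(-\bq))$ injects into $H^1(\cO(\bp-\bq))^{\oplus N}=V/T$. Let $V'\subset V$ be its preimage. The $\theta_a$ generate $\mathcal T$ away from $\bp$, so the image of $\phi$ is $V'$. Riemann-Roch gives
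\[
\rk V'=Nd+d+3s+3g-3=\dim Y-s .
\]

A vector $v$ in the normal cone determines a square zero extension of $U$. Its image in $V/T$ is the obstruction to extending $f$ as a map to $\bP^N$ with $f^*H_0=\bp$ and with the prescribed values at $\bq$. These values lie in $X$, so this class is the image of the corresponding obstruction for maps to $X$, which lies in $H^1(\mathcal T(-\bq))$. Thus $v\in V'$. Forgetting the constraints sends $v$ to its obstruction class in $H^1(f^*T_X)$. Up to sign, this class is its image under the obstruction theory \cite[Sections 4 and 6]{BF}.

So $\phi^{-1}(\Gamma_\alpha)$ is an affine bundle over $\Gamma_\alpha$ of dimension $\rk\widetilde E+s$, and it maps to $C_\alpha$. The preimage of $C_\alpha$ under the smooth map $\widetilde E|_U\to E$ has the same dimension. This proves dominance.
\end{proof}

\subsection{Degree Estimates}

\begin{proof}[Proof of Proposition \ref{factorial}]
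On $\oM$ the class $\kappa=\kappa_1$ is ample, and the Hodge bundle and the classes $\lambda$, $\psi_i$, $\kappa-\psi_i$ are nef \cite{ACG}. The Wronskian at the first point gives $\lambda\le\binom{g+1}2\psi_1$. So $B_0:=\kappa+\lambda+\sum\psi_i\le Cn^2\kappa$. Weil-Petersson volumes satisfy $V_{g,k}\le C^{g+k}(2g+k)!$ by \cite{Grushevsky} and \cite[Lemma 3.2]{Mirzakhani}. Hence $\int_{\oM}B_0^{\dim\oM}\le n^{Cn}$.

The bundles $T^\vee$ and $V^\vee$ are nef. The bundle $\widetilde E^\vee$ is an iterated extension of Hodge bundles and line bundles $\psi_i^j$ with $-c-1\le j\le1$. All ranks and dimensions below are at most $Cn$. By Lemma \ref{bezout}(1), the class $\xi+B_0$ has top self-intersection at most $n^{Cn}$ on $Y$. Put $B:=\zeta_G+\xi+B_0$ and $\Delta_\alpha:=\int_{\overline{\Gamma_\alpha}}B^{\dim Y}$. Lemma \ref{bezout}(2) gives
\begin{equation}\label{mass}
\sum m_\alpha\Delta_\alpha\le n^{Cn}.
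\end{equation}

Fix $\alpha$ and let $Y':=\overline{\Gamma_\alpha}\times_{\oM}P_{\widetilde E}$. Put $\Xi:=(c+2)\xi+\zeta_G+\zeta_{\widetilde E}$. The class $B':=\Xi+(c+2)B_0$ is ample on $Y'$, and $B'\le\zeta_{\widetilde E}+2(c+2)B$. The closure of $\phi^{-1}(\Gamma_\alpha)$ is an irreducible component of the zero locus of the section $(v,\tilde e)\mapsto\phi(\tilde e)-v$ of $V(\Xi)$. By Lemma \ref{bezout}(1) and (3), its degree with respect to $B'$ is at most $n^{Cn}\Delta_\alpha$.

Let $W$ be the closure of $\phi^{-1}(\Gamma_\alpha)$ in $Y'\times_{\oM}\oM_{g,d+s}(X,\beta)\times_MP_E$. Over $W$, let $\mathrm{st}$ be the contraction from the domain of the stable map to the stable pointed curve. The sections $f^*x_j$ generate $L$, and they agree generically with the regular sections $(1,z)$ of $\cO(\bp+\pi^*\xi)$. So the generic isomorphism extends to a map $L\to\mathrm{st}^*\cO(\bp+\pi^*\xi)$. Since $\mathrm{st}_*\omega=\omega$, we obtain a generic isomorphism
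\[
E^\vee\to\pi_*\omega(c\bp)^{\oplus b}\otimes\cO(c\xi).
\]
Its determinant gives $c_1(E^\vee)\le b\lambda+rc\,\xi$. Its dual extends $\widetilde E\to E$ to a map $\widetilde E\to E(c\xi)$, which gives $\zeta_E\le\zeta_{\widetilde E}+c\,\xi$. Hence $\eta\le CnB'$ on $W$.

The map $W\to\overline{C_\alpha}$ is surjective and representable. On its general fiber $B'$ is a nef and big Cartier class, so it has degree at least $1$ there. Therefore
\[
\int_{\overline{C_\alpha}}\eta^r\le\int_W\eta^r(B')^{\dim W-r}\le(Cn)^r\int_W(B')^{\dim W}\le n^{Cn}\Delta_\alpha .
\]
Now apply \eqref{Nbound} and \eqref{mass}.
\end{proof}

\section{Wall-Crossing}\label{wall}

In this section we separate from each rank one sheaf the part which lies on surfaces of low degree, and we bound the Euler characteristic of what remains. We fix a large degree cutoff $D$ and put $t:=\lceil A\sqrt D\rceil$. The constant $A$ is sufficiently large in terms of $(X,H)$. From now on, constants implicit in $O(\cdot)$ do not depend on $A$.

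\subsection{Weights}

For a class $v$ in the numerical Grothendieck group, let
\[
k(v):=H^2\ch_1(v),\qquad e(v):=-H\ch_2(v),\qquad \nu(v):=-\chi(v).
\]
Let $p(x):=\chi(\cO(xH))=hx^3/6+(c_2\cdot H)x/12$. If $v$ has rank one, let
\[
j(v):=k(v)/h,\qquad \bar d(v):=e(v)+\frac{k(v)^2}{2h}\in\tfrac1{2h}\bZ,\qquad \nu^\circ(v):=\nu(v)+p(j(v)).
\]
For a divisor class $m$, let $v(m,\beta)$ have Chern character $e^m(1-\beta)$. The class of $I_Z(m)$ is then $v(m,[Z])-\chi(\cO_Z)\pt$. Writing $m=jH+m_\perp$ with $H^2m_\perp=0$, we have
\begin{equation}\label{dbar}
\bar d(v(m,\beta))=H\cdot\beta-\tfrac12Hm_\perp^2 .
\end{equation}
By the Hodge index theorem, rank one torsion free sheaves have $\bar d\ge0$. Equality forces $m_\perp=0$, and then $j\in\bZ$ because $H$ is primitive.

Put $b:=h+2$ and $c:=bh-1>h^2$. For $v$ of rank one and $\gamma$ of rank zero, define the \emph{weights}
\[
w(v):=\bar d(v)+\frac h{2c}\,j(v)(j(v)-1),\qquad w(\gamma):=e(\gamma)-\frac b2k(\gamma)^2+\frac12k(\gamma).
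\]
Direct substitution gives $w(\gamma+\gamma')=w(\gamma)+w(\gamma')-bk(\gamma)k(\gamma')$ and
\begin{equation}\label{square}
w(v+\gamma)=\bar d(v)+w(\gamma)+\frac h{2c}\,i(i-1),\qquad i:=j(v)+bk(\gamma).
\end{equation}

\begin{defn}
Let $\cI$ be the set of rank one classes with $k(v)\le0$ and $w(v)\le D$, such that either $\bar d(v)>0$, or $\bar d(v)=0$ and $j(v)\in\bZ$. Put $K:=\sqrt{2chD}$. Let $\cJ$ be the set of rank zero classes with $0<k(\gamma)\le K$, $e(\gamma)\ge tk(\gamma)$ and $w(\gamma)\le D$.
\end{defn}

On $\cI$ we have $0\le\bar d\le w\le D$ and $|k|\le K$. Suppose that $|k(v)|\le3K$, $0<k(\gamma)\le2K$ and $e(\gamma)\ge tk(\gamma)$. Each of the following three quantities equals $e(\gamma)+O(\sqrt D)k(\gamma)$, so
\begin{equation}\label{increase}
w(\gamma),\quad w(v+\gamma)-w(v),\quad \bar d(v+\gamma)-\bar d(v)\ \ \ge\ tk(\gamma)/2 .
\end{equation}

Let $\mathcal V$ consist of formal $\bQ$-linear combinations of symbols $x^v$, $v\in\cI$. Let $\fg$ consist of formal combinations of symbols $x^\gamma$ and $\partial_\gamma$, $\gamma\in\cJ$. In both cases we allow only finitely many terms below each value of $\nu$. With $\chi(\cdot,\cdot)$ the Euler form, define
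\[
[x^\gamma,x^{\gamma'}]=0,\qquad[\partial_\gamma,x^{\gamma'}]=\chi(\gamma,\gamma')x^{\gamma+\gamma'},\qquad[\partial_\gamma,\partial_{\gamma'}]=\chi(\gamma,\gamma')\partial_{\gamma+\gamma'},
\]
\[
x^\gamma\cdot x^v=x^{v+\gamma},\qquad\partial_\gamma\cdot x^v=\chi(\gamma,v-[\cO_X])\,x^{v+\gamma},
\]
where symbols indexed outside $\cI$ or $\cJ$ are zero.

This truncation is consistent. By \eqref{increase}, if $v$ and $v+\gamma+\gamma'$ lie in $\cI$, then so does $v+\gamma$. Adding a class of $\cJ$ to a class with $k>K$ or $w>D$ does not return it to $\cJ$. Such classes also act by zero, since \eqref{square} and $h/8c<1/2h$ give $w(v+\gamma)\ge w(\gamma)$. So $\fg$ is a nilpotent Lie algebra acting on $\mathcal V$. We let $y$ act by subtracting $\pt$ from the index. Then all of these operations are linear over $\bQ((y))$.

Choose signs $\sigma(v)$ with $\sigma(v+v')=(-1)^{\chi(v,v')}\sigma(v)\sigma(v')$ and $\sigma(\pt)=1$. Given Laurent series $z_\beta$ indexed by effective classes, with $z_0=1$, define
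\[
\Psi(z):=\sum_{v(m,\beta)\in\cI}\sigma(v(m,\beta))\,z_\beta\,x^{v(m,\beta)}.
\]
This sum has at most $D^C$ terms. Let $\Psi^0$ be the sum of the terms with $v(m,\beta)=[\cO(jH)]$. All the other terms have $\bar d>0$.

\subsection{Cores}

Let $\cF$ consist of zero and the pure two-dimensional sheaves all of whose subsheaves satisfy $e\ge tk$. It is closed under subsheaves and extensions. Let $\cC$ consist of the sheaves $E$ with class in $\cI$ whose torsion subsheaf $T$ lies in $\cF$ and has $k(T)\le K$. By \eqref{increase}, we then have $[E/T]\in\cI$ and $k(T)\le2\bar d(E)/t$.

\begin{defn}
A quotient $E\to B$ is \emph{small} if $B\in\cF$ and $k(B)\le K$. A \emph{core} is a sheaf in $\cC$ with no nonzero small quotient.
\end{defn}

\begin{lemma}\label{decomp}
A sheaf $E$ with class in $\cI$ lies in $\cC$ if and only if it has a small quotient whose kernel is a core. This quotient is unique.
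\end{lemma}
\begin{proof}
Let $E\in\cC$ have a small quotient $B$ with kernel $E'$. The torsion $T'$ of $E'$ lies in $\cF$, and $w(E'/T')\ge0$. So \eqref{increase} shows that $E'\in\cC$ and $k(B)\le2D/t\le K/2$.

It follows that the image of $E$ in the sum of two small quotients is small. So is the quotient obtained by following $B$ with a small quotient of $E'$. Hence a small quotient $B_{\max}$ with maximal $k$ dominates all the others, and its kernel is a core. If $E'$ is a core, then $E'\to B_{\max}$ is zero, so $B=B_{\max}$.

Conversely, suppose that $E$ is an extension of a small quotient $B$ by a core. Then $k(B)\le2D/t$ by \eqref{increase}. The torsion of $E$ is an extension of a subsheaf of $B$ by the torsion of the core. So it lies in $\cF$ and has $k\le4D/t\le K$.
\end{proof}

\begin{lemma}\label{core}
Each core $E$ satisfies $\nu^\circ(E)\ge-C\sqrt D\,\bar d(E)$.
\end{lemma}
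\begin{proof}
Put $a:=2t$ and let $T$ be the torsion of $E$. We first show that $H^2(E(aH))=0$, using Reider's method \cite{Reider}. If this fails, Serre duality gives a nonsplit extension
\[
0\to\cO(-aH)\to G\to E\to0 .
\]
The torsion $T_G$ of $G$ embeds in $T$. So $\overline G:=G/T_G$ satisfies
\[
k(\overline G)=-ah+k_0\ \text{ with }|k_0|\le2K,\qquad e(\overline G)\le-a^2h/2+D .
\]
A slope semistable rank two sheaf has $e\ge-k^2/4h$, by the Bogomolov inequality and the Hodge index theorem. As $A$ is large, $\overline G$ is unstable. Choose $0\to G_1\to\overline G\to G_2\to0$ with $G_1,G_2$ torsion free of rank one and $k(G_1)>k(G_2)$.

The map $\cO(-aH)\to G_2$ is nonzero. Otherwise $G_1/\cO(-aH)\subset T/T_G$, so $k(G_1)\le-ah+K$, whereas $k(G_1)>-ah/2-K$. Hence $G_2^{\vee\vee}=\cO(S-aH)$ for an effective divisor $S$. We have $S\ne0$ because the extension is nonsplit, and $s:=H^2S<ah/2+K$. Since $\bar d(G_1),\bar d(G_2)\ge0$,
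\[
-\frac{a^2h}2+D\ \ge\ e(\overline G)\ \ge\ -\frac{(k_0-s)^2+(s-ah)^2}{2h}.
\]
This gives $s(a/2-3K)\le D+2K^2$, and so $s\le K$.

The sheaf $B:=G_2/\cO(-aH)\subset\cO_S(S-aH)$ is a nonzero quotient of $E$. Any nonzero subsheaf of $B$ is contained in some $\cO_{S_1}(S_1-aH)$, $0<S_1\le S$, with cokernel of dimension at most one. So it has $k=s_1:=H^2S_1$ and $e\ge as_1-s_1^2/2h\ge ts_1$. Thus $B$ is small, which is a contradiction.

Next we bound $h^0(T(aH))$, following the projection method of \cite{Simpson}. Embed $X$ by a multiple of $H$ and project the support of $T$ finitely to $\bP^2$. The pushforward $\mathcal E$ of $T(aH)$ is torsion free of rank $r\le Ck(T)$. Its module structure is given by maps $\mathcal E\to\mathcal E(1)$. Consider the first step of its Harder-Narasimhan filtration after which the slope drops by more than $1$, or $\mathcal E$ itself if there is none. This step is preserved by these maps, so it comes from a subsheaf of $T(aH)$ and has slope at most $Ca$. Hence $\mu_{\max}(\mathcal E)\le Ca+r$. By the Grauert-M\"ulich theorem \cite[Chapter 3]{HL}, all summands of $\mathcal E$ on a general line have degree at most $Ca+2r$. Restricting $\mathcal E,\mathcal E(-1),\dots$ to this line gives
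\[
h^0(T(aH))\le r(Ca+2r+1)^2\le Ck(T)D\le C\sqrt D\,\bar d(E).
\]

Finally, write $E/T=I_Z(m)$. By \eqref{dbar}, $|m_\perp|^2\le C\bar d(E)$ and $|m|=O(\sqrt D)$, so $m+aH$ is ample. Kodaira vanishing gives
\[
h^0(I_Z(m+aH))\le\chi(\cO(m+aH))\le p(j(E)+a)+C\sqrt D\,\bar d(E).
\]
Here we used $j(E/T)\le j(E)$, and $|m_\perp|\le C|m_\perp|^2$, which holds because $m_\perp$ lies in a lattice. On the other hand, Riemann-Roch and the vanishing of $H^2$ give
\[
p(j(E)+a)-\nu^\circ(E)-a\bar d(E)=\chi(E(aH))\le h^0(E(aH)).
\]
The lemma follows.
\end{proof}

\subsection{The Wall-Crossing Identity}

Define
\begin{equation}\label{defG}
\mathsf G:=\prod_{\mathsf p}\exp\Big(-\sum_\gamma\sigma(\gamma)\DT(\gamma)\big(\partial_\gamma+\chi(\gamma,[\cO_X])x^\gamma\big)\Big)\in\exp\fg .
\end{equation}
The product runs over reduced Hilbert polynomials $\mathsf p$ in decreasing order. The sum runs over $\gamma\in\cJ$ with reduced Hilbert polynomial $\mathsf p$. By boundedness, only finitely many terms occur below each value of $\nu$.

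\begin{prop}\label{crossing}
Every class $v$ in the support of $\mathsf G\Psi(\PT)$ satisfies $\nu^\circ(v)\ge-C\sqrt D\,\bar d(v)$.
\end{prop}
\begin{proof}
We work in the Hall algebra of \cite[Section 3]{JS}, truncated to classes in $\cI$, $\cJ$ and zero. Let $1_\cF$, $1_\cC$, $1_{\rm core}$ and $1_{\rm tf}$ be the characteristic functions of $\cF$, $\cC$, cores and rank one torsion free sheaves. In each class these sets are constructible, by boundedness. The torsion filtration and Lemma \ref{decomp} give
\[
1_\cF*1_{\rm tf}=1_\cC=1_{\rm core}*1_\cF .
\]
Harder-Narasimhan filtrations give $1_\cF=\prod_{\mathsf p}\exp(\sum_\gamma\bar\epsilon^\gamma)$, where $\bar\epsilon^\gamma$ is Joyce's logarithm of the semistable locus. Hence
\[
1_{\rm core}=\prod_{\mathsf p}\exp\Big(\operatorname{ad}\sum_\gamma\bar\epsilon^\gamma\Big)1_{\rm tf}.
\]

By \cite[Theorems 3.11 and 5.14]{JS}, the $\bar\epsilon^\gamma$ lie in a Lie subalgebra which has a Lie algebra morphism to the span of symbols $\tilde\lambda^v$, with $[\tilde\lambda^v,\tilde\lambda^{v'}]=(-1)^{\chi(v,v')}\chi(v,v')\tilde\lambda^{v+v'}$. It sends $\bar\epsilon^\gamma$ to $-\DT(\gamma)\tilde\lambda^\gamma$. Rank one torsion free sheaves are stable, so the same applies to $1_{\rm tf}$.

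Identify $x^v$ with $\sigma(v)\tilde\lambda^v$ for $v\in\cI$. A rank one torsion free sheaf is an ideal sheaf tensored with a line bundle. So, by the DT/PT correspondence, $1_{\rm tf}$ maps to $\Psi(\PT)$ times a unit of $\bQ[[y]]$. Therefore $\mathsf G\Psi(\PT)$ times this unit is supported on classes of cores. Now apply Lemma \ref{core}.
\end{proof}

\section{Eliminating the Surface Invariants}\label{elim}

We now construct polynomial functions of $\Psi(z)$ which are invariant under $\exp\fg$, by putting each orbit into a normal form. Applied to Proposition \ref{crossing}, these give relations among the $\PT_\beta$ alone.

\subsection{Words}

Let $\rho(x):=x+x^2/10D$. It is superadditive for $x\ge0$, and $\rho(x)\le1.1x$ on $[0,D]$. For $v\in\cI$, let $d^*(v):=\bar d(v)$ if $j(v)\in\bZ$, and $d^*(v):=\bar d(v)-1/4h$ otherwise. Then $d^*\ge\bar d/2$, and $d^*(v(m,\beta))\ge H\cdot\beta$ by \eqref{dbar}.

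For $\gamma\in\cJ$ with $k=k(\gamma)$, define its two \emph{test classes}
\[
\gamma_{(i)}:=\gamma+[\cO((i-bk)H)]\in\cI,\qquad i=0,1 .
\]
By \eqref{square}, both have weight $w(\gamma)$. Since $k(\gamma_{(i)})=ih-ck<0$ and $c>h$, a test class determines $\gamma$ and $i$.

Put $\varphi(x):=\frac h6(bh/c)^2x^3$. Define $\tilde\nu(v):=\nu(v)+\varphi(j(v))$ and $\tilde\nu(\gamma):=\tilde\nu(\gamma_{(0)})$. On $\cI$ and $\cJ$ we have $|\tilde\nu-\nu|\le CD^{3/2}$.

\begin{defn}
A \emph{word} is a tuple $(v;\gamma_1,\dots,\gamma_s)$ with $s\ge0$, $v\in\cI$ and $\gamma_l\in\cJ$, whose sum $v^+$ lies in $\cI$. We call $v$ its \emph{source}. We put $k_l:=k(\gamma_l)$ and
\[
i:=j(v)+b\sum_lk_l,\qquad\Sigma:=\sum_{l<l'}k_lk_{l'},\qquad\delta:=\rho(w(v^+))-\rho(d^*(v))-\sum_l\rho(w(\gamma_l)).
\]
\end{defn}

\begin{lemma}\label{words}
Each word satisfies
\[
\delta\ge\Sigma+\frac h{2c}\max(0,i(i-1)),\qquad\Big|\tilde\nu(v^+)-\nu^\circ(v)-\sum_l\tilde\nu(\gamma_l)\Big|\le C\sqrt D\,(1+\delta).
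\]
\end{lemma}
\begin{proof}
Let $W:=d^*(v)+\sum w(\gamma_l)$. If $i(i-1)<0$, then $j(v)\notin\bZ$ and $\frac h{2c}i(i-1)\ge-1/4h$. So \eqref{square} gives
\[
w(v^+)\ge W-b\Sigma+\frac h{2c}\max(0,i(i-1)).
\]
By \eqref{increase},
\[
\rho(W)-\rho(d^*(v))-\sum\rho(w(\gamma_l))\ge\frac1{5D}\sum_{l<l'}w(\gamma_l)w(\gamma_{l'})\ge\frac{A^2}{20}\Sigma .
\]
We have $0\le W-b\Sigma\le W=O(D)$, and $1\le\rho'=O(1)$ in this range. The first inequality follows because $A$ is large.

For the second, write $\tilde\nu(\gamma)=\nu(\gamma)+\psi(k(\gamma))$, where $\psi(k):=\varphi(-ck/h)-p(-bk)$ is a cubic without constant term. With $k:=\sum k_l$, the quantity to be bounded is
\[
\Big[\psi(k)-\sum\psi(k_l)\Big]+\Big[\varphi\Big(i-\frac{ck}h\Big)-\varphi\Big(-\frac{ck}h\Big)-p(i-bk)+p(-bk)\Big].
\]
The first bracket is $O(k\Sigma)$. In the second, the terms in $k^2i$ cancel by the choice of $\varphi$, leaving $O(|i|+ki^2+|i|^3)$. Since $k,|i|=O(\sqrt D)$, the result follows from the first inequality.
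\end{proof}

\subsection{Normal Forms}

We define a $\bQ((y))$-linear map $\Pi:\mathcal V\to\fg$. The $\gamma$ component of $\Pi(\Phi)$ is the combination of $x^\gamma$ and $\partial_\gamma$ which, applied to $\Psi^0$, has the same coefficients as $\Phi$ at $\gamma_{(0)}$ and $\gamma_{(1)}$. This is a $2\times2$ integer linear system with entries $O(D^{3/2})$. Its determinant is $\pm(e(\gamma)-bk(\gamma)^2+k(\gamma)/2)\ne0$. So $\Pi$ is well defined and its matrix entries are at most $D^C$.

Let $\mathcal A$ be the set of $\Phi\in\mathcal V$ for which $\Phi-\Psi^0$ is supported where $\bar d>0$. It is preserved by $\exp\fg$.

\begin{lemma}\label{normal}
For each $\Phi\in\mathcal A$ there is a unique $\xi=\xi(\Phi)\in\fg$ with $\Pi(e^\xi\Phi)=0$. Suppose that $\Theta\ge\sqrt D$ and that $\nu^\circ\ge-\Theta\bar d$ on the support of $\Phi$. Then $\nu\ge-C\Theta D$ on the supports of $\xi$ and $e^\xi\Phi$. The same holds with both lower bounds replaced by upper bounds of the opposite sign.
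\end{lemma}
\begin{proof}
Expand $e^\xi\Phi-\Psi^0$ as a sum over words. Call a word \emph{leading} if its source is a term of $\Psi^0$, $s=1$ and $i\in\{0,1\}$. The leading words contribute exactly $\xi$ to $\Pi(e^\xi\Phi)$, and $\Pi(\Psi^0)=0$. So our equation is
\begin{equation}\label{fixed}
\xi=-\Pi\big(\text{sum over the non-leading words}\big).
\end{equation}
By Lemma \ref{words}, each non-leading word in this expansion has $\delta\ge0$ and
\begin{equation}\label{gap}
d^*(v)\ge1/4h\quad\text{or}\quad\delta\ge1/4h .
\end{equation}
In particular $w(\gamma_l)<w(v^+)$ for all $l$. The weights in $\cJ$ take finitely many values, so \eqref{fixed} determines $\xi$ by induction on the weight.

We claim that $\tilde\nu(\gamma)\ge-C_1\Theta\rho(w(\gamma))$ on the support of $\xi$, for a large constant $C_1$. Assume this in lower weights. By Lemma \ref{words} and \eqref{gap}, a non-leading word has
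\[
\tilde\nu(v^+)\ge-2\Theta d^*(v)-C_1\Theta\sum\rho(w(\gamma_l))-C\sqrt D\,(\delta+d^*(v)),
\]
with $C$ independent of $C_1$. Passing from a test class $\gamma_{(i)}$ to $\gamma$ changes $\tilde\nu$ by at most $C\sqrt D$, which is absorbed into the last term. For $C_1$ large the result is at least $-C_1\Theta\rho(w(v^+))$. This proves the claim. The same inequality bounds the support of $e^\xi\Phi-\Psi^0$, since leading words end at test classes, where the total coefficient is zero. The proof of the upper bounds is identical.
\end{proof}

For effective $\beta$ with $0<H\cdot\beta\le D$, let $\Lambda_\beta(z)\in\bQ((y))$ be $\sigma(v(0,\beta))$ times the coefficient of $x^{v(0,\beta)}$ in $e^{\xi(\Psi(z))}\Psi(z)$. For $0<r<1$ and Laurent polynomials $z_\beta$, define
\[
\|z\|_r:=\sum_{\beta\ne0}\|z_\beta\|\,r^{\rho(H\cdot\beta)} .
\]
Similarly, let $\|\xi\|_r$ be the sum of the absolute values of the coefficients of $\xi$, weighted by $r^{\rho(w(\gamma))}$.

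\begin{prop}\label{relations}
The functions $\Lambda_\beta(z)$, and the finitely many components of $\xi(\Psi(z))$ over $\bQ((y))$, are polynomials in $z$. Their coefficients are Laurent polynomials of width at most $CD^{3/2}$, when we use basis vectors with $\nu=0$. All classes which occur have $|\ch_1|,|\ch_2|\le D^C$. Moreover:
\begin{enumerate}
\item Each monomial $z_{\beta_1}\cdots z_{\beta_s}$ which occurs has $\sum\rho(H\cdot\beta_l)\le\rho(D)$. If it occurs in $\Lambda_\beta-z_\beta$, then $H\cdot\beta_l<H\cdot\beta$ for all $l$.
\item There is $\epsilon=D^{-C}$ so that $r\le\epsilon^{4h}$ and $\|z\|_r\le\epsilon$ imply $\|\xi\|_r\le1$ and $\|\Lambda(z)-z\|_r\le\epsilon/100$.
\item $\ord\Lambda_\beta(\PT)\ge-CD^{3/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
Iterating \eqref{fixed} from $\xi=0$ reaches the solution in finitely many steps, which gives polynomiality. Riemann-Roch and \eqref{dbar} give $|\nu^\circ(v(m,\beta))|\le C\sqrt D\,\bar d(v(m,\beta))$. So the widths are bounded by Lemma \ref{normal}.

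Each term of the iteration is built from a list of sources. Since $\delta\ge0$, the sum of $\rho(d^*)$ over this list is at most $\rho$ of the final weight. Every word contributing to $\Lambda_\beta-z_\beta$ is non-leading, because $k(v(0,\beta))=0$, and has $s\ge1$. Together with \eqref{gap}, this gives (1).

It also shows that at most $CD$ sources in the list come from $\Psi(z)-\Psi^0$. The classes $\ch_1$ modulo $H$ and $\ch_2$ modulo $H^2$ are additive and vanish on the $[\cO(jH)]$. Also $k$ and $e$ are $O(D)$. Hence all classes which occur have $|\ch_1|,|\ch_2|\le D^C$, and all structure constants which occur are at most $D^C$.

For (2), let $\alpha$ be the sum of the absolute values of the coefficients of $\Psi(z)-\Psi^0$, weighted by $r^{\rho(d^*)}$. Put $r':=r^{1/4h}$ and $x:=\|\xi\|_r$. Each word gains a factor $r^\delta$. So by \eqref{gap} there is $B=D^C$ with the following properties:
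\begin{itemize}
\item $\alpha\le B(r'+\|z\|_r)$;
\item the right-hand side of \eqref{fixed} has norm at most $B\alpha e^{Bx}+Br'(e^{Bx}-1)$;
\item $\|\Lambda(z)-z\|_r\le B(\alpha+r')(e^{Bx}-1)$.
\end{itemize}
Take $\epsilon=1/(4800B^5)$. Then $\alpha\le2B\epsilon$, and the iteration preserves the bound $x\le4B\alpha\le1/B$. Hence $\|\Lambda(z)-z\|_r\le48B^5\epsilon^2=\epsilon/100$.

For (3), put $\xi:=\xi(\Psi(\PT))$ and $\xi':=\xi(\mathsf G\Psi(\PT))$. Uniqueness in Lemma \ref{normal} gives
\begin{equation}\label{compare}
e^\xi=e^{\xi'}\mathsf G .
\end{equation}
So $\Psi(\PT)$ and $\mathsf G\Psi(\PT)$ have the same normal form. Apply Lemma \ref{normal} to the latter, with $\Theta=C\sqrt D$ from Proposition \ref{crossing}, and note that $\nu(v(0,\beta))=0$.
\end{proof}

\section{Main Argument}\label{argument}

We now combine the relations of Proposition \ref{relations} with the Gromov-Witten estimate.

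\subsection{Taylor Coefficients}

For a Laurent polynomial $a$, let $J_\ell(a)$ be the sum of the absolute values of the Taylor coefficients of $a(e^{iu})$ of order at most $\ell$. This seminorm is submultiplicative.

\begin{lemma}\label{taylor}
\begin{enumerate}
\item If $a$ has width at most an integer $L\ge1$, then $J_\ell(a)\le(\ell+1)L^\ell\|a\|$ and $\|a\|\le(2L)^{CL}J_{2L}(a)$.
\item We have $|n_{0,\beta}|\le(2d)^{Cd}$, and $J_\ell(F_\beta)\le(2\ell)^{C\ell}$ for $\ell\ge d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $j$th Taylor coefficient of $a=\sum a_my^m$ is $\frac{i^j}{j!}\sum a_mm^j$. This gives the first bound in (1). The second follows by Lagrange interpolation on $\{-L,\dots,L\}$.

M\"obius inversion of $N_{0,\beta}=\sum_{k\mid\beta}n_{0,\beta/k}/k^3$ and Proposition \ref{factorial} bound $n_{0,\beta}$. By \eqref{GV},
\[
F_\beta(e^{iu})=\sum_gN_{g,\beta}u^{2g-2}-\sum_{k\mid\beta}\frac{n_{0,\beta/k}}{k\,(2\sin(ku/2))^2}.
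\]
The coefficients of $(2\sin(ku/2))^{-2}$ of order at most $\ell$ are at most $Ck^\ell$. So Proposition \ref{factorial} gives the last bound.
\end{proof}

\subsection{The Birkhoff Factorization}

\begin{prop}\label{growth}
We have $\|F_\beta\|\le\exp(Cd^{3/2}\log2d)$.
\end{prop}
\begin{proof}
Let $\tau(D)\ge0$ be the least number such that $\|F_\beta\|\le e^{\tau(D)d}$ whenever $d\le D$. We will show that, for large $D$,
\begin{equation}\label{recursion}
\tau(D)\le1.1\,\tau(2D/3)+C\sqrt D\log D .
\end{equation}
Since $1.1\sqrt{2/3}<1$, this gives $\tau(D)\le C\sqrt D\log2D$, as required.

\emph{Step 1: a linear relation.} Work modulo classes of degree greater than $D$, and truncate each $F^0_\beta$ modulo $y^{\lceil D^3\rceil}$. By \eqref{castelnuovo} and Proposition \ref{relations}(1), this changes $\Lambda_\beta(\PT)$ only in orders at least $D^3-CD^2\ge0$. So Proposition \ref{relations}(3) remains true.

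Let $\mathcal B$ be the set of effective classes with $2D/3<d\le D$. Put
\[
U:=\sum_{\beta\in\mathcal B}F_\beta Q^\beta,\qquad Z:=\exp\Big(\sum_\beta F^0_\beta Q^\beta+\sum_{\beta\notin\mathcal B}F_\beta Q^\beta\Big).
\]
The truncated stable pair series is $Z(1+U)$. Let $r:=e^{-\tau(2D/3)}D^{-C_2}$, with $C_2$ a large constant. The norm $\|\cdot\|_r$ is submultiplicative on series without constant term, because $\rho$ is superadditive. Lemma \ref{taylor}(2) therefore gives $\|Z-1\|_r\le\epsilon/4$, and we also have $r\le\epsilon^{4h}$.

Since $2\rho(2D/3)>\rho(D)$, Proposition \ref{relations}(1) shows that $\Lambda(Z(1+U))$ is an affine function of $U$. Write its components in $\mathcal B$ as $a+(1+N)U$. The matrix $N$ is strictly triangular with respect to degree. The entries of $a$ and $N$ are Laurent polynomials of width at most $D^C$. Apply Proposition \ref{relations}(2) to $Z(1+U')$ for all $U'$ supported on $\mathcal B$ with $\|U'\|_r\le\epsilon/4$. This gives $\|a\|_r\le1$ and $\|N\|\le1/10$, where matrices have the operator norm for $\|\cdot\|_r$. Finally, there is an integer $L$ with $D\le L\le CD^{3/2}$ and
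\begin{equation}\label{onesided}
\ord\big(a+(1+N)U\big)\ge-L .
\end{equation}

\emph{Step 2: a two-sided relation.} Let a bar denote $y\mapsto y^{-1}$. Since $\overline U=U$, the vector $\bar a+(1+\overline N)U$ has no exponents above $L$. Put
\[
M:=(1+\overline N)(1+N)^{-1}-1,\qquad\text{so that }\|M\|\le1/4 .
\]
Write $[\cdot]_{<0}$ for the part with negative exponents. This operation does not increase the norm. So the equation $S=-[M+SM]_{<0}$ has a solution with $\|S\|\le1/3$. By triangularity, it is reached after at most $D$ iterations, so its entries have width at most $D^C$.

The matrix $\Phi_-:=1+S$ has no positive exponents, and $\Phi_+:=(1+S)(1+M)$ has no negative exponents. Define
\[
P:=\Phi_+(1+N)=\Phi_-(1+\overline N).
\]
Then $\|P\|,\|P^{-1}\|\le2$. Multiply \eqref{onesided} by $\Phi_+$ and its conjugate by $\Phi_-$. We find that $PU+\Phi_+a$ has no exponents below $-L$, and that $PU+\Phi_-\bar a$ has none above $L$. Hence
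\[
R:=PU+[\Phi_+a]_{<-L}+[\Phi_-\bar a]_{>L}
\]
has width at most $L$.

\emph{Step 3: interpolation.} The last two terms of $R$ have norm at most $2$. These terms and the entries of $P$ have width at most $D^C$. There are at most $D^C$ classes in $\mathcal B$, and their weights are at most $1$. So Lemma \ref{taylor} gives
\[
\sum_{\beta\in\mathcal B}J_{2L}(R_\beta)\,r^{\rho(H\cdot\beta)}\le D^{CL}.
\]
By Lemma \ref{taylor}(1) again, $\|R\|_r\le D^{CL}$. Applying $P^{-1}$ gives $\|U\|_r\le D^{CL}$. Thus
\[
\|F_\beta\|\le D^{CL}r^{-1.1d}\quad\text{for }\beta\in\mathcal B,
\]
which proves \eqref{recursion}.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
M\"obius inversion in \eqref{GV} gives
\[
\sum_m\Omega(\beta,m)(-y)^m=n_{0,\beta}\,(2-y-y^{-1})+(2-y-y^{-1})^2\sum_{k\mid\beta}\frac{\mu(k)}kF_{\beta/k}(y^k).
\]
The first bound follows from Proposition \ref{growth} and Lemma \ref{taylor}(2).

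For the second, put $\theta:=1-(1+d^2+|n|)^{-1}$ and use the submultiplicative norm $|a|_\theta:=\sum|a_m|\theta^m$. Let $\beta'$ have degree $d'\le d$. By \eqref{castelnuovo}, Proposition \ref{growth} and Lemma \ref{taylor}(2),
\[
|F^0_{\beta'}+F_{\beta'}|_\theta\le(1-\theta)^{-2}\exp\big(Cd'\sqrt d\log2d\big).
\]
There are at most $(2d)^{Cd}$ ways to write $\beta$ as an ordered sum of nonzero effective classes, and each has at most $d$ terms. Exponentiating gives
\[
|\PT_\beta|_\theta\le(1-\theta)^{-2d}\exp\big(Cd^{3/2}\log2d\big).
\]
Since $\theta^{-|n|}\le e$, the bound for $P_{n,\beta}$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
We prove the following by induction on $k\ge1$. Suppose that $R\ge2$ is an integer and that $\gamma$ is a rank zero class with $k(\gamma)=k$, $|e(\gamma)|\le R$, $|\nu(\gamma)|\le R^2$ and $\DT(\gamma)\ne0$. Then
\begin{equation}\label{induction}
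|\ch_2(\gamma)|\le R^{C_k},\qquad|\DT(\gamma)|\le\exp\big(C_kR^{3/2}\log R\big),
\end{equation}
where $C_k$ depends only on $k$ and $(X,H)$. The theorem follows by taking $R$ of order $\sqrt n$. By boundedness we may assume that $R$ is large.

Let $\gamma':=\gamma\otimes\cO(-4RH)$ and $D:=5kR$. Then $\DT(\gamma')=\DT(\gamma)$, and
\[
3kR\le e(\gamma')\le D,\qquad\chi(\gamma')=\chi(\gamma)+4Re(\gamma)+8kR^2\ge3R^2 .
\]
So $\gamma'\in\cJ$ for large $R$.

Consider $\xi$ and $\xi'$ from \eqref{compare}. By Proposition \ref{crossing} and Lemma \ref{normal}, $\xi'$ is supported where $\nu\ge-CD^{3/2}$. Hence it has no $\gamma'$ component.

By \eqref{castelnuovo} and Lemma \ref{normal} with $\Theta=CD$, the support of $\xi$ has $\nu\ge-CD^2$. By Proposition \ref{relations} it also has $|\ch_1|,|\ch_2|\le D^C$. The coefficients of $\xi$ with $\nu\le D^3$ depend only on $\PT$ truncated at order $2D^3$. By Theorem \ref{main}, Proposition \ref{relations}(2) applies to this truncation with $r=\exp(-C\sqrt D\log D)$. So these coefficients are at most $\exp(CD^{3/2}\log D)$.

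Now expand $\xi'=\log(e^\xi\mathsf G^{-1})$ using \eqref{defG} and the Baker-Campbell-Hausdorff formula, and take the coefficient of $\partial_{\gamma'}$. This expresses $\pm\DT(\gamma')$ as a coefficient of $\xi$ plus a sum of products, each weighted by structure constants. Each product has between $2$ and $k$ factors. Each factor is a coefficient of $\xi$ or an invariant $\DT$, in a class of $\cJ$ with smaller $k$, and these classes add up to $\gamma'$.

All of these classes have $0\le e\le D$. They also have $\nu\ge-C_kD^2$. For semistable sheaves this follows by twisting until $0\le e<k$ and using boundedness. Since the values of $\nu$ add up to a negative number, each satisfies $|\nu|\le C_kD^2$ after enlarging $C_k$.

The induction hypothesis and the bounds for $\xi$ therefore apply to every factor. In particular, the number of products and the structure constants are bounded by a power of $R$. This gives the second inequality in \eqref{induction}. At least one term is nonzero, so $\ch_2(\gamma')$ is bounded by a power of $R$ as well. This gives the first inequality.
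\end{proof}

\end{document}
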